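# Boundary null controllability of coupled parabolic systems without geometric conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $d\ge2$, boundary null controllability of parabolic systems with fewer controls than equations has been known only on product domains or under the geometric control condition for waves. We prove that on almost every smooth domain, a constant-coefficient system is null controllable from any open part of the boundary, in any time, if and only if it satisfies the Kalman condition. The resonances and minimal control times found on intervals and cylinders are therefore exceptional in higher dimension. We also solve the problem on every analytic domain with connected boundary when the diffusion matrix is the identity, and on every Lipschitz polyhedron for the two-equation cascade.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected open set. Let $(\lambda_k,\phi_k)$ be its Dirichlet eigenvalues and a real orthonormal eigenbasis. Throughout, $\Gamma$ is a nonempty relatively open subset of $\partial\Omega$, and "smooth" means $C^\infty$. Consider

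$$\partial_ty=D\Delta y+Ay\ \text{ in }(0,T)\times\Omega,\qquad y=1_\Gamma Bu\ \text{ on }(0,T)\times\partial\Omega. \tag{1}$$

Here $D,A\in\mathbb R^{n\times n}$, $B\in\mathbb R^{n\times m}$, and the eigenvalues of $D$ have positive real parts. Solutions are defined by transposition.

The system is *null controllable in time $T$* if every $y(0)\in L^2(\Omega)^n$ can be driven to $y(T)=0$ by some $u\in L^2((0,T)\times\Gamma)^m$. The *cost* is the best constant in $\|u\|\le K\|y(0)\|$.

Projecting (1) on $\phi_k$ gives a finite-dimensional system with matrices $(A-\lambda_kD,\,DB)$. Hence the Kalman condition is necessary:

$$\operatorname{rank}\big[DB,\ (A-\lambda_kD)DB,\ \dots,\ (A-\lambda_kD)^{n-1}DB\big]=n\quad\text{for all }k. \tag{K}$$

For $D=I$ it is the usual rank condition on $(A,B)$. The model case is the cascade

$$\partial_ty_1=\Delta y_1,\qquad \partial_ty_2=\Delta y_2+y_1,\qquad y_1|_{\partial\Omega}=1_\Gamma u,\qquad y_2|_{\partial\Omega}=0. \tag{2}$$

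### Previous results

A single heat equation is null controllable from any $\Gamma$ in any time [13, 16]. For constant-coefficient systems with *interior* controls, a Kalman condition is necessary and sufficient [3, 18]. Boundary control of systems in dimension $d\ge2$ is a long-standing open problem; see the survey [4]. To my knowledge, the best previous results are the following.

- **Intervals.** Condition (K) is not sufficient [12, 5]. With distinct diffusion coefficients there can be a positive, even infinite, minimal control time [6].
- **Product domains.** The one-dimensional theory extends to cylinders [9], and rectangles controlled on two sides are treated in [10]. Ammar Khodja, Benabdallah, González-Burgos, Morancey and de Teresa [7] construct biorthogonal families on cylinders and show that minimal times persist there.
- **Large control regions.** Symmetric and cascade couplings are treated in [1, 2] by transmutation from waves. This requires $\Gamma$ to satisfy the geometric control condition.
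- **Arbitrary $\Omega$ and $\Gamma$.** Only approximate controllability criteria were known [21], even for (2).

### New results

We use *almost every* in the sense of prevalence [15]. Let $\Omega_0$ be a smooth domain with boundary $\Sigma$ and outer normal $\mathbf n$. Fix a cutoff $\chi$ with $\chi(0)=1$, supported in the range of the collar coordinate $s$. For $h$ in

$$\mathcal U=\{h\in C^\infty(\Sigma):\|h\|_\infty\|\chi'\|_\infty<1\},$$

the map $\Phi_h(p+s\mathbf n(p))=p+(s+\chi(s)h(p))\mathbf n(p)$, extended by the identity, is a diffeomorphism of $\mathbb R^d$. The domain $\Omega_h=\Phi_h(\Omega_0)$ is bounded by the normal graph of $h$.

A property holds for **almost every smooth domain** if, for each $\Omega_0$, there are a Borel set $Z\subset\mathcal U$ and a random function $\xi$, with compactly supported law in $C^\infty(\Sigma)$, such that:

- $\Omega_h$ has the property for all $h\in\mathcal U\setminus Z$;
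- $\mathbb P(h_0+\xi\in Z)=0$ for every $h_0\in C^\infty(\Sigma)$.

In particular, the property then holds on a $C^\infty$-dense set of domains.

**Theorem 1.** *For almost every smooth domain $\Omega\subset\mathbb R^d$, $d\ge2$, the following holds simultaneously for all $n,m,D,A,B$, all $\Gamma$ and all $T>0$. System (1) is null controllable in time $T$ if and only if (K) holds. In that case, for every $\varepsilon>0$, the cost is at most $\exp(C_\varepsilon T^{-1-\varepsilon})$ for $T\le1$.*

An exceptional set of domains cannot be avoided. On a ball, take radial eigenfunctions $\phi,\tilde\phi$ with eigenvalues $\lambda\ne\tilde\lambda$, scaled so that $\partial_\nu\phi=-\partial_\nu\tilde\phi$. Then $D=I$, $A=\operatorname{diag}(\lambda,\tilde\lambda)$, $B=(1,1)^T$ satisfy (K), but $(\phi,\tilde\phi)$ is an unobservable adjoint state.

The method also treats the system whose minimal time on cylinders is computed in [7].

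**Theorem 2.** *Let $q\in C^\infty(\mathbb R^d;\mathbb R)$, $D=I$, $A=-\operatorname{diag}(0,q(x))$ and $B=(b_1,b_2)^T$ with $b_1b_2\neq0$. For almost every smooth domain, (1) is null controllable in every time, from every $\Gamma$ on which $q\not\equiv0$.*

The next two theorems have no exceptional set. In both, the cost is at most $e^{C/T}$ for $T\le1$.

**Theorem 3.** *Let $\partial\Omega$ be real-analytic, let $\Gamma$ meet each of its connected components, and let $D=I$. For every $T>0$, (1) is null controllable in time $T$ if and only if*

$$\text{no complex Dirichlet eigenfunction }\varphi\text{ of }\Delta+A^T\text{ satisfies }B^T\partial_\nu\varphi=0\text{ on }\Gamma. \tag{H}$$

Condition (H) is Fattorini's criterion for approximate controllability. It follows from (K) when no two distinct eigenvalues of $A$ differ by some $\lambda_k-\lambda_l$ [21]. This covers (2) and its $n\times n$ analogues.

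**Theorem 4.** *On every Lipschitz polygon or polyhedron, (2) is null controllable from every $\Gamma$ in every time.*

Whether (2) is null controllable on *every* smooth domain is not settled here.

### The main idea

The observation is a normal derivative $\partial_\nu f$, where $f=\Delta f=0$ on $\partial\Omega$. To use (K) one needs $\partial_\nu\Delta f$ as well. For an interior observation the corresponding step is just differentiation, but at the boundary it is not.

A ripple of frequency $\kappa$ on a flat boundary changes $\partial_\nu f$, when the latter is very small, by $-\partial_\nu\Delta f/(2\kappa)$ times the ripple. We prove a monotonicity inequality of this kind on arbitrary smooth domains. We then use many more independent ripples than there are eigenfunctions below a given frequency. This shows that on almost every domain, smallness of $\partial_\nu f$ forces smallness of $\partial_\nu\Delta f$.

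The argument is a quantitative form of transversality under boundary perturbation [14], combined with the net argument used for smallest singular values of random matrices. The principle that irregular boundaries reveal information is familiar in scattering theory [11].

## 2. Reduction to low frequencies

Unmarked norms are $L^2$ norms. Let $\mathcal A=D^T\Delta+A^T$ with Dirichlet conditions, and let $\mathcal C\varphi=(DB)^T\partial_\nu\varphi|_\Gamma$. For $\varphi(t)=e^{t\mathcal A}\varphi(0)$, put

$$N_\varphi(T)=\Big(\int_0^T\|\mathcal C\varphi(t)\|^2dt\Big)^{1/2}.$$

By duality, null controllability with cost at most $K$ is equivalent to $\|\varphi(T)\|\le KN_\varphi(T)$ for all $\varphi(0)\in H_0^1$.

Let $\mathcal L=-\Delta+V$, where $V=\operatorname{diag}(0,q)$ for Theorem 2 and $V=0$ otherwise. For $\mu\ge2$, let $E_\mu$ be the span of the eigenfunctions of $\mathcal L$ with eigenvalue at most $\mu^2$. We use the same notation for scalar and vector functions.

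The semigroup preserves each eigenspace of $\mathcal L$. On the eigenspace of $\lambda$, its norm is at most $Ce^{-c\lambda t}$ for $0\le t\le1$. Weyl's bound and elliptic regularity give, for $F\in E_\mu$,

$$\dim E_\mu\le C\mu^d,\qquad \|\mathcal AF\|+\|\mathcal CF\|\le C\mu^2\|F\|,\qquad \|F\|_{C^r}\le\mu^{C_r}\|F\|. \tag{3}$$

The last bound is used only on smooth domains. On a polyhedron we shrink $\Gamma$ so that it lies compactly in a face.

We also use the Lebeau–Robbiano spectral inequality. For $V=0$ and any nonempty open $O\subset\Omega$,

$$\|F\|\le e^{C\mu}\|F\|_{L^2(O)},\qquad F\in E_\mu. \tag{4}$$

It holds on smooth domains and on Lipschitz polyhedra [8, Theorem 3].

The next lemma is the iteration of [16] in Miller's form [19]. It applies to any observation operator that is bounded on the domain of $\mathcal L$.

**Lemma 5.** *Let $1\le\sigma<2$. Suppose that for all large $\mu$,*

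$$\|\varphi(0)\|\le e^{C\mu^\sigma}N_\varphi(1/\mu)\quad\text{whenever }\varphi(0)\in E_\mu. \tag{5}$$

*Then all solutions satisfy $\|\varphi(T)\|\le e^{CT^{-\beta}}N_\varphi(T)$ for $T\le1$, where $\beta=\sigma/(2-\sigma)$.*

*Proof.* Fix $L\ge2$. For small $\tau$, define $\mu$ by $\mu^{2-\sigma}=L/\tau$, so that $1/\mu\le\tau/2$. Split $\varphi$ into its components in $E_\mu$ and $E_\mu^\perp$. Apply (5) to the first, starting at time $\tau/2$. On $[\tau/2,\tau]$, the second has graph norm at most $C\tau^{-1}e^{-c\tau\mu^2}\|\varphi(0)\|$. Therefore

$$\|\varphi(\tau)\|\le e^{K\mu^\sigma}\big(N_\varphi(\tau)+e^{-cL\mu^\sigma}\|\varphi(0)\|\big),$$

with $K,c$ independent of $L$. Choose $cL\ge2^{1+\beta}K$ and set $w(\tau)=e^{-2K(L/\tau)^\beta}=e^{-2K\mu^\sigma}$. Then

$$w(\tau)\|\varphi(\tau)\|-w(\tau/2)\|\varphi(0)\|\le w(\tau)^{1/2}N_\varphi(\tau).$$

For small $T$, apply this on the intervals $(2^{-k}T,2^{1-k}T)$, $k\ge1$, and sum. The left sides telescope, giving $w(T/2)\|\varphi(T)\|\le CN_\varphi(T)$. Larger $T$ follow. ∎

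**Lemma 6.** *On a smooth domain, for any $\Gamma$ and $T\le1$,*

$$\|\varphi(T)\|\le e^{C/T}\|\partial_\nu\varphi\|_{L^2((0,T)\times\Gamma)}.$$

*Proof.* Push a part of $\Gamma$ outwards to obtain a smooth domain $\tilde\Omega\supset\Omega$. Choose a ball $O\subset\tilde\Omega\setminus\overline\Omega$.

On $\tilde\Omega$, the system with $n$ independent interior controls in $O$ is null controllable with cost $e^{C/T}$. For $V=0$ this follows from Lemma 5, since (3) and (4) give (5) with $\sigma=1$ for the observation $\varphi|_O$. In Theorem 2 the equations decouple, and this is the scalar result of [13].

Control the extension by zero of $y(0)$. The trajectory has norm at most $e^{C/T}\|y(0)\|$ in $L^2(0,T;H_0^1(\tilde\Omega))$. Its trace on $\partial\Omega$ is thus an $n$-component boundary null control supported in $\Gamma$, with the same type of bound. Duality gives the claim. ∎

## 3. Recovering $\partial_\nu\Delta f$ from $\partial_\nu f$

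**Proposition 7.** *Fix a smooth real symmetric $n\times n$ potential $V$ on $\mathbb R^d$ and a vector $b\in\mathbb R^n$. Almost every smooth domain has the following property. For all large integers $j$, all $F\in E_j$ with $\|F\|\le1$, and all $x\in\partial\Omega$, the function $f=b\cdot F$ satisfies*

$$|\partial_\nu f|\le j^{-3j}\ \text{ on }\partial\Omega\cap B(x,e^{-j})\quad\Longrightarrow\quad|\partial_\nu\Delta f(x)|\le e^{-j}. \tag{6}$$

Theorem 1 needs only the scalar case $V=0$, $f=F$. In all cases $f$ and $\Delta f=b\cdot(VF-\mathcal LF)$ vanish on $\partial\Omega$.

We identify $\partial\Omega_h$ with $\Sigma$ through $\Phi_h$, and write $\|\eta\|_s=\|(1-\Delta_\Sigma)^{s/2}\eta\|_{L^2(\Sigma)}$.

### 3.1 The random perturbation

For large $j$, set

$$a=j^{-j},\qquad\rho=e^{-4j},\qquad R=j^{d+1}.$$

Choose a $\rho$-net $\mathcal P_j\subset\Sigma$ with at most $e^{Cj}$ points. For $p\in\mathcal P_j$, let $\mathcal B$ be the geodesic ball of centre $p$ and radius $\rho$.

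Since $\dim\Sigma\ge1$, the ball $\mathcal B$ contains $R$ disjoint balls of radius $\rho^2$. Rescale a fixed bump function to each of them to obtain $\zeta_1,\dots,\zeta_R$. Set $\eta_i=\eta_{j,p,i}=(1-\Delta_\Sigma)\zeta_i$, normalized in $L^2(\Sigma)$. The $\eta_i$ are orthonormal. For $v\in\mathbb R^R$, the function $\eta=\eta_v=\sum v_i\eta_i$ satisfies

$$\|\eta\|_{C^r}\le e^{C_rj}|v|,\qquad\|\eta\|_{-1/2}\ge e^{-Cj}|v|,\qquad\|\eta\|_{-3/2}\le C\rho\|\eta\|_{-1/2}. \tag{7}$$

The first bound follows by scaling. The second follows from the first and $|v|^2\le\|\eta\|_{-1/2}\|\eta\|_{1/2}$. For the third, write $\eta=(1-\Delta_\Sigma)\zeta$ with $\zeta$ supported in $\mathcal B$. Log-convexity of Sobolev norms and Poincaré's inequality give $\|\zeta\|_{1/2}/\|\zeta\|_{3/2}\le\|\zeta\|_0/\|\zeta\|_1\le C\rho$.

For $g\in C^1(\Sigma)$ we also have

$$\|(g-g(p))\eta\|_{-1/2}\le C\rho^{1/2}\|g\|_{C^1}\|\eta\|_{-1/2}. \tag{8}$$

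To see this, cut off $g-g(p)$ at scale $\rho$ outside $\mathcal B$. Multiplication by the result has norm $O(\rho\|g\|_{C^1})$ on $L^2$ and $O(\|g\|_{C^1})$ on $H^1$. Interpolation and duality give (8).

With independent variables $\omega_{j,p,i}$, uniform on $[-1,1]$, define

$$\xi=\sum_{j\ge j_0}j^{-j}\sum_{p\in\mathcal P_j}\sum_{i\le j^{d+1}}\omega_{j,p,i}\,\eta_{j,p,i}.$$

By (7) this converges in every $C^r$, uniformly in the variables. Its law therefore has compact support.

Let $Z_{j,p}$ be the set of $h\in\mathcal U$ for which some $F\in E_j(\Omega_h)$ with $\|F\|\le1$ satisfies

$$\sup_{\mathcal B}|\partial_\nu f|\le a^3,\qquad\partial_\nu\Delta f(p)\ge e^{-j}/2.$$

This set is closed in $\mathcal U$, because normalized eigenfunctions with bounded eigenvalues, pulled back to $\Omega_0$, are precompact in $C^\infty$. Hence $Z=\limsup_j\bigcup_{p\in\mathcal P_j}Z_{j,p}$ is Borel.

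If $h\notin Z$, then (6) holds for large $j$. Indeed, take $p\in\mathcal P_j$ within $\rho$ of $x$ and apply $h\notin Z_{j,p}$ to $\pm F$. By (3), $|\partial_\nu\Delta f(x)|\le e^{-j}/2+j^C\rho\le e^{-j}$.

Fix $h_0$ and $\vartheta<1$, and put $h=h_0+\xi$. We shall prove that for large $j$ and all $p\in\mathcal P_j$,

$$\mathbb P\big(h\in Z_{j,p},\ \|h\|_\infty\|\chi'\|_\infty\le\vartheta\big)\le j^{-j}. \tag{9}$$

The proposition then follows from the Borel–Cantelli lemma, on letting $\vartheta\uparrow1$.

### 3.2 Parametrizing the spectral subspaces

Condition on all variables except $\omega=(\omega_{j,p,i})_{i\le R}\in Q=[-1,1]^R$. Then $h(\omega)=h(0)+a\eta_\omega$. We may assume that the constraint involving $\vartheta$ holds at some point of $Q$. For large $j$, all the $h(\omega)$ then lie in a compact subset of $\mathcal U$ depending only on $h_0$ and $\vartheta$. All constants below are therefore independent of $j,p,\omega$ and the conditioned variables.

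Let $\mathcal L_\omega$ be the pullback to $\Omega_0$ of $\mathcal L$ on $\Omega_{h(\omega)}$. Its domain is fixed and its coefficients depend smoothly on $\omega$. By (7),

$$\|\mathcal L_\omega-\mathcal L_{\omega'}\|_{H^{r+2}\to H^r}\le ae^{C_rj}.$$

By Weyl's bound there is $\Lambda\in[j^2+1,j^2+2]$ such that the circle $|z|=\Lambda$ has distance at least $cj^{-d}$ from the spectrum of $\mathcal L_0$. Self-adjointness before pullback, elliptic regularity and a Neumann series give, on this circle,

$$\|(z-\mathcal L_\omega)^{-1}\|_{H^r\to H^{r+2}}\le j^{C_r} \tag{10}$$

for each fixed $r\ge 0$ and large $j$. By the resolvent identity, the projections

$$\Pi_\omega=\frac1{2\pi i}\oint_{|z|=\Lambda}(z-\mathcal L_\omega)^{-1}dz$$

satisfy $\|\Pi_\omega-\Pi_{\omega'}\|_{H^r\to H^r}\le ae^{C_rj}$.

Let $Y$ be the real range of $\Pi_0$. Then $\dim Y\le Cj^d$, and $\|G\|_{C^r}\le j^{C_r}\|G\|$ on $Y$. The map $\Pi_\omega$ sends $Y$ onto the real range of $\Pi_\omega$, with inverse of norm at most 2. So every $F\in E_j(\Omega_{h(\omega)})$ with $\|F\|\le1$ has the form

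$$F=(\Pi_\omega G)\circ\Phi_{h(\omega)}^{-1},\qquad G\in Y,\quad\|G\|\le C_0. \tag{11}$$

For any $F$ of the form (11) and $f=b\cdot F$, define two functions on $\Sigma$:

$$g_0(\omega,G)=\partial_\nu f,\qquad g_1(\omega,G)=\partial_\nu\Delta f.$$

They are linear in $G$, and

$$\|g_i(\omega,G)\|_{C^1}\le j^C\|G\|,\qquad\|g_i(\omega,G)-g_i(\omega',G)\|_\infty\le ae^{Cj}\|G\|. \tag{12}$$

### 3.3 The monotonicity inequality

**Lemma 8.** *Let $\|G\|\le C_0$ and $\omega\in Q$. Suppose that $\sup_{\mathcal B}|g_0(\omega,G)|\le\sqrt a$ and $g_1(\omega,G)(p)\ge e^{-j}/4$. If $j$ is large, then for all $v\in\mathbb R^R$,*

$$-\int_\Sigma\eta_v\,(v\cdot\nabla_\omega)g_0(\omega,G)\,dS\ \ge\ ae^{-Cj}|v|^2.$$

*Proof.* Write $\eta=\eta_v$, $h=h(\omega)$ and $\Omega=\Omega_h$. We differentiate along $h+\epsilon\eta$ at $\epsilon=0$, with $G$ fixed, so that $v\cdot\nabla_\omega=a\,\partial_\epsilon$. The velocity field $X$ of the deformation is given by $X\circ\Phi_h=\chi(s)\eta\,\mathbf n$.

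For a family $w_\epsilon$ of functions on the moving domains, let

$$w'=\partial_\epsilon(w_\epsilon\circ\Phi_{h+\epsilon\eta})\circ\Phi_h^{-1}-X\cdot\nabla w$$

be the derivative at a fixed point of space. It commutes with $\Delta$ and $V$. For the families below it is smooth up to the boundary, by elliptic regularity.

If $w_\epsilon$ vanishes on the moving boundary, then $w'=-\kappa\eta\,\partial_\nu w$ on $\partial\Omega$, where $\kappa=\mathbf n\cdot\nu\ge c>0$. In particular,

$$f'=-\kappa g_0\eta,\qquad\Delta f'=-\kappa g_1\eta\qquad\text{on }\partial\Omega. \tag{13}$$

*Step 1. We show that*

$$\|\Delta^2f'\|_{H^{-1}(\Omega)}\le j^C\|\eta\|_{-1/2}. \tag{14}$$

Put $\tilde G=G\circ\Phi_{h+\epsilon\eta}^{-1}$ and $u_z=(z-\mathcal L)^{-1}\tilde G$ for $|z|=\Lambda$. Then

$$(z+\Delta-V)u_z'=-X\cdot\nabla\tilde G\ \text{ in }\Omega,\qquad u_z'=-\kappa\eta\,\partial_\nu u_z\ \text{ on }\partial\Omega.$$

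For $\psi\in L^2$ and $\theta=(z-\mathcal L)^{-1}\psi$, Green's formula gives

$$\int_\Omega u_z'\cdot\psi=-\int_\Omega(X\cdot\nabla\tilde G)\cdot\theta-\int_{\partial\Omega}\kappa\eta\,\partial_\nu u_z\cdot\partial_\nu\theta.$$

In the volume term, integrate first in the collar variable $s$. The right side then takes the form $\int_\Sigma\eta\,\gamma\,dS$. By the trace theorem and (10),

$$\|\gamma\|_{1/2}\le j^C\|\theta\|_{H^2}\le j^C\|\psi\|.$$

Hence $\|u_z'\|\le j^C\|\eta\|_{-1/2}$.

We have $\Delta u_z=(V-z)u_z+\tilde G$, and polynomials in $z$ integrate to zero on the circle. Therefore

$$\Delta^2F=\frac1{2\pi i}\oint\big((V-z)^2+[\Delta,V]\big)u_z\,dz.$$

Differentiating this identity proves (14), since $[\Delta,V]$ has order one.

*Step 2. The main term.* Let $\mathcal H\zeta$ be the harmonic extension to $\Omega$ of a boundary function $\zeta$. For $\theta\in H^2\cap H_0^1$,

$$\int_\Omega\mathcal H\zeta\,\Delta\theta=\int_{\partial\Omega}\zeta\,\partial_\nu\theta.$$

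The normal trace maps $H^2\cap H_0^1$ onto $H^{1/2}$, and $H^3\cap H^1_0$ into $H^{3/2}$. By duality,

$$\|\mathcal H\zeta\|\asymp\|\zeta\|_{-1/2},\qquad\|\mathcal H\zeta\|_{H^{-1}(\Omega)}\le C\|\zeta\|_{-3/2}. \tag{15}$$

By (13) and (14),

$$\Delta f'=-\mathcal H(\kappa g_1\eta)+r,\qquad r\in H_0^1,\quad\|r\|_{H^1}\le j^C\|\eta\|_{-1/2}.$$

Write $dS_\Sigma=J\,dS_{\partial\Omega}$, where $J$ is smooth and $J\ge c>0$. Using (7), (8), (12) and (15), we obtain

$$
\begin{aligned}
-\int_\Omega\mathcal H(J\eta)\,\Delta f'
&=(J\kappa g_1)(p)\,\|\mathcal H\eta\|^2+O(j^C\rho^{1/2})\|\eta\|_{-1/2}^2\\
&\ge ce^{-j}\|\eta\|_{-1/2}^2\ \ge\ e^{-Cj}|v|^2.
\end{aligned}\tag{16}
$$

Here we used $\rho^{1/2}=e^{-2j}$.

*Step 3. The remaining terms.* Differentiate $g_0=(\nu\cdot\nabla f)\circ\Phi_{h+\epsilon\eta}$. The derivative of $\nu$ is tangential and $\nabla f$ is normal, so

$$\partial_\epsilon g_0=\partial_\nu f'+\eta\,\nabla^2f(\mathbf n,\nu).$$

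Write $\mathbf n=\kappa\nu+\mathbf t$ with $\mathbf t$ tangential. Since $f=\Delta f=0$ on $\partial\Omega$,

$$\nabla^2f(\mathbf n,\nu)=\partial_{\mathbf t}g_0-\kappa(\operatorname{div}_{\partial\Omega}\nu)\,g_0.$$

Green's formula now gives

$$\int_\Sigma\eta\,\partial_\epsilon g_0=\int_\Omega\mathcal H(J\eta)\Delta f'-\int_{\partial\Omega}\kappa g_0\eta\,\partial_\nu\mathcal H(J\eta)+\int_\Sigma\eta^2\,\nabla^2f(\mathbf n,\nu).$$

Integrate $\partial_{\mathbf t}g_0$ by parts. By (7), the last two integrals are then bounded by

$$e^{Cj}|v|^2\sup_{\mathcal B}|g_0|\le e^{Cj}j^{-j/2}|v|^2.$$

For large $j$ this is less than half the lower bound in (16). ∎

### 3.4 Proof of (9)

Take an $a^4$-net $\mathcal N$ in the ball $\{G\in Y:\|G\|\le C_0\}$, with $\#\mathcal N\le a^{-5\dim Y}$. If $h(\omega)\in Z_{j,p}$, then by (11) and (12), for some $G\in\mathcal N$ the point $\omega$ belongs to

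$$S_G=\Big\{\omega\in Q:\ \sup_{\mathcal B}|g_0(\omega,G)|\le2a^3,\ \ g_1(\omega,G)(p)\ge e^{-j}/3\Big\}.$$

If $S_G\ne\emptyset$, then (12) shows that the hypotheses of Lemma 8 hold on all of $Q$. For $\omega,\omega+v\in S_G$, integrate that lemma along the segment joining them:

$$ae^{-Cj}|v|^2\le\Big|\int_\Sigma\eta_v\big(g_0(\omega+v,G)-g_0(\omega,G)\big)\Big|\le Ca^3|v|.$$

So $S_G$ has diameter at most $a$ for large $j$, and probability at most $a^R$. The conditional probability of the event in (9) is therefore at most

$$a^{R-5\dim Y}\le a^{\,j^{d+1}-Cj^d}\le a.$$

This proves (9) and Proposition 7. ∎

## 4. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Let $\Omega$ satisfy Proposition 7 for the scalar Laplacian, and assume (K). By Lemma 5, it suffices to prove (5) for each $\sigma\in(1,2)$.

If (5) fails, there are a sequence $\mu\to\infty$ and solutions $\varphi=\varphi_\mu$ with

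$$\varphi(0)\in E_\mu,\qquad\|\varphi(0)\|=1,\qquad N_\varphi(1/\mu)\le e^{-\mu^\sigma}.$$

Call a sequence of functions *negligible* if, for some $s>1$, it is $O(e^{-\mu^s})$ uniformly on $[0,1/\mu]\times K$ for every compact $K\subset\Gamma$. We use two facts.

**(a)** *For each fixed $i$, $\partial_t^i\mathcal C\varphi$ is negligible.* By (3), every fixed derivative of $\mathcal C\varphi$ is bounded by a power of $\mu$. Rescale time to $[0,1]$ and interpolate between these bounds and the $L^2$ bound.

**(b)** *If $f(t)\in E_\mu$, $\|f(t)\|\le\mu^C$ and $\partial_\nu f$ is negligible, then $\partial_\nu\Delta f$ is negligible.* Let $s$ be the exponent for $\partial_\nu f$ and choose $1<s'<s$. Apply (6) to $\mu^{-C}f(t)$ with $j=\lceil\mu^{s'}\rceil$. This is allowed because $E_\mu\subset E_j$ and $3j\log j=o(\mu^s)$. It gives $|\partial_\nu\Delta f|\le\mu^Ce^{-\mu^{s'}}$ on compact subsets of $\Gamma$.

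Let $\mathcal K(\lambda)$ be the matrix obtained by stacking the blocks $(DB)^T(A^T-\lambda D^T)^i$, $0\le i<n$. Set $\pi=\det(\mathcal K^T\mathcal K)$. By (K), this polynomial is positive at every $\lambda_k$, so $\inf_k\pi(\lambda_k)>0$. Moreover

$$\pi(\lambda)I=\mathcal Q(\lambda)\mathcal K(\lambda),\qquad\mathcal Q=\operatorname{adj}(\mathcal K^T\mathcal K)\,\mathcal K^T,$$

and $\mathcal Q$ is a matrix polynomial.

The blocks of $\mathcal K(-\Delta)\varphi$ are $(DB)^T\partial_t^i\varphi$, whose normal derivatives are negligible by (a). Applying (b) a fixed number of times to each component shows that $\partial_\nu\pi(-\Delta)\varphi$ is negligible.

The function $\pi(-\Delta)\varphi$ also solves the adjoint system. Apply Lemma 6 to it, with $T=1/\mu$, on a nonempty open set compactly contained in $\Gamma$. For some $s>1$,

$$\|\pi(-\Delta)\varphi(1/\mu)\|\le Ce^{C\mu-\mu^s}.$$

By (3), the left side is at least $e^{-C\mu}\inf_k\pi(\lambda_k)$. This is a contradiction for large $\mu$. ∎

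**Proof of Theorem 2.** Use Proposition 7 with $V=\operatorname{diag}(0,q)$ and $b=(b_1,b_2)$. Shrink $\Gamma$ so that $q$ does not vanish on it, and argue by contradiction as above with $f=b\cdot\varphi$.

The proofs of (a) and (b) show that $\partial_\nu f$, $\partial_\nu\partial_tf$ and $\partial_\nu\Delta f$ are negligible. Since $(\Delta-\partial_t)f=b_2q\varphi_2$, the function $\partial_\nu\varphi_2$ is negligible, and then so is $\partial_\nu\varphi_1$. Lemma 6 gives the contradiction. ∎

Theorem 1 also provides biorthogonal families of the kind studied in [7], with no product structure.

**Corollary 9.** *On almost every smooth domain, for all $n,T,\Gamma$ and $\varepsilon>0$, the family $\{t^re^{-\lambda_kt}\partial_\nu\phi_k\}_{k\ge1,\ 0\le r<n}$ has a biorthogonal family in $L^2((0,T)\times\Gamma)$ with norms at most $C\exp(\lambda_k^{1/2+\varepsilon})$.*

*Proof.* Take $D=I$, $B=e_1$, and $A$ the nilpotent matrix with $Ae_i=e_{i+1}$ for $i<n$. The observations are $\sum c_{k,r}t^re^{-\lambda_kt}\partial_\nu\phi_k/r!$, where the $c_{k,r}$ are the coefficients of $\varphi(0)$. For $\tau\le\min(T,1)$, Theorem 1 gives

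$$|c_{k,r}|\le Ce^{\lambda_k\tau}\|\varphi(\tau)\|\le Ce^{\lambda_k\tau+C\tau^{-1-\varepsilon}}N_\varphi(T).$$

Take $\tau=\min(T,1,\lambda_k^{-1/2})$ and apply the Riesz representation theorem. ∎

## 5. Analytic and polyhedral domains

We use classical propagation of smallness in the following form.

**(PS)** Let $g$ be real-analytic on a connected analytic manifold, with bounds $|\partial^\alpha g|\le MC^{|\alpha|}\alpha!$ in fixed charts. Let $O$ be a nonempty open subset. On compact sets, each fixed derivative of $g$ is bounded by $CM^{1-\theta}\|g\|_{L^2(O)}^\theta$ for some $\theta>0$.

This follows from [8, Theorem 4] along a chain of balls. The same conclusion holds in two other standard situations:

- $g$ is holomorphic and bounded by $M$ on a disc, and $O$ is a real segment (the two-constants theorem);
- $g$ is harmonic, and $\|g\|_{L^2(O)}$ is replaced by the norm of its Cauchy data on a piece of hyperplane (interior Hölder stability for the Cauchy problem).

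Let $\varphi_0=\varphi(0)\in E_\mu$ with $\|\varphi_0\|=1$, and put $N=N_\varphi(1/\mu)$. We may assume $N\le1$. Call a quantity *small* if it is at most $e^{C\mu}N^\theta$, with $C,\theta>0$ independent of $\mu$ and $\varphi_0$. Sums of small quantities, their positive powers, and their products with $e^{C\mu}$ are small.

It suffices to show that $\|\varphi_0\|$ is small. This gives (5) with $\sigma=1$, and Lemma 5 then gives controllability with cost $e^{C/T}$.

Define the entire function

$$W(s)=\sum_{i\ge0}\frac{s^{2i}}{(2i)!}\mathcal A^i\varphi_0.$$

It satisfies $W''=\mathcal AW$ and $\|W(s)\|\le e^{C\mu|s|}$.

**Lemma 10.** *On each fixed complex disc, $\|\mathcal CW(s)\|$ is small. The same holds for each fixed $s$-derivative.*

*Proof.* The function $z\mapsto\mathcal Ce^{z\mathcal A/\mu}\varphi_0$ is bounded by $e^{C\mu}$ on $|z|\le3$, and its $L^2(0,1)$ norm is $\sqrt\mu\,N$. By (PS), applied to its scalar products with unit vectors, its supremum $\delta$ on $|z|\le1$ is small.

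Cauchy's estimates give $\|\mathcal C\mathcal A^i\varphi_0\|\le i!\,\mu^i\delta$. Since $(2i)!\ge(i!)^2$, we get $\|\mathcal CW(s)\|\le e^{\mu|s|^2}\delta$. Derivatives follow from Cauchy's estimates. ∎

### Proof of Theorem 3

Condition (H) is clearly necessary, so assume it. Testing it on functions $e\phi_1$ with $e\in\mathbb C^n$ shows that $(A,B)$ satisfies the rank condition.

*Step 1. High frequencies are observable from the whole boundary.* We claim that there are $k_0$ and $S$ such that every $\psi=\sum_{k>k_0}\psi_k\phi_k\in E_\mu$ satisfies

$$\|\psi\|\le C\mu^n\|B^T\partial_\nu W_\psi\|_{L^2((0,2S)\times\partial\Omega)}. \tag{17}$$

Here $W_\psi$ is defined like $W$, with $\psi$ in place of $\varphi_0$.

For large $k$, put $\omega_k=\sqrt{\lambda_k}$ and $M_k=\sqrt{\lambda_k-A^T}-\omega_k$, using the binomial series. Then $\omega_kM_k\to-A^T/2$. Expanding $\cos(s\omega_k+sM_k)$ gives

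$$B^TW_\psi(s)=\sum_{r\ge0}s^rw_r(s),\qquad w_r(s)=\frac1{r!}\sum_k\cos\Big(\omega_ks+\frac{r\pi}2\Big)B^TM_k^r\psi_k\,\phi_k.$$

Each $w_r$ solves the free Dirichlet wave equation, and its energy norm is

$$e_r=\frac1{r!}\Big(\sum_k\lambda_k|B^TM_k^r\psi_k|^2\Big)^{1/2}.$$

For large $k$, the bounded matrices $\omega_kM_k$ inherit the rank condition uniformly. This gives the first inequality below. The Cayley–Hamilton theorem for the same matrices gives the second:

$$\|\psi\|\le C\mu^n\sum_{i<n}e_i,\qquad e_r\le\frac{C^r}{r!\,\omega_{k_0}}\sum_{i<n}e_i\quad(r\ge n). \tag{18}$$

By the multiplier theorem [17], there is $S_0\ge1$ such that the energy norm of a free wave $w$ is equivalent to $\|\partial_\nu w\|_{L^2(I\times\partial\Omega)}$ on every interval $I$ of length $S_0$.

Let $S\ge S_0$ and $s_0\in[0,S]$. Apply this equivalence to the free wave $\sum_{r<n}s_0^rw_r$ on $I=[s_0,s_0+S_0]$. On $I$ we have $|s^r-s_0^r|\le CS^{r-1}$ for $r<n$. By Lagrange interpolation, the maximum over $s_0$ of the energy norm of this wave is at least $c\sum_{r<n}S^re_r$. Hence

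$$c\sum_{r<n}S^re_r\le C\|B^T\partial_\nu W_\psi\|_{L^2((0,2S)\times\partial\Omega)}+C\sum_{r<n}S^{r-1}e_r+\frac{Ce^{CS}}{\omega_{k_0}}\sum_{r<n}e_r.$$

Choose first $S$ and then $k_0$ large enough to absorb the last two terms. With (18), this proves (17).

*Step 2. Smallness propagates along the boundary.* Let

$$p(z)=\prod_{k\le k_0}\det(z+\lambda_k-A^T),\qquad\psi=p(\mathcal A)\varphi_0.$$

Then $\psi$ has no modes $k\le k_0$, and $W_\psi=p(\partial_s^2)W$. By Lemma 10, $B^T\partial_\nu W_\psi(s)$ is small in $L^2(\Gamma)$ for $0\le s\le2S$.

For $f\in E_\mu$, the function $\cosh(r\sqrt{-\Delta})f$ is harmonic on $\mathbb R\times\Omega$ and vanishes on the analytic boundary. By analytic boundary regularity [20], $\partial_\nu f$ satisfies the bounds in (PS) on $\partial\Omega$, with $M=e^{C\mu}\|f\|$.

Since $\Gamma$ meets every component of $\partial\Omega$, (PS) shows that $B^T\partial_\nu W_\psi(s)$ is small on all of $\partial\Omega$. By (17), $\|p(\mathcal A)\varphi_0\|$ is small.

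*Step 3. The remaining modes.* The operator $p(\mathcal A)$ is block diagonal with blocks $p(A^T-\lambda_k)$. All but finitely many of them have uniformly bounded inverses. So $X=\ker p(\mathcal A)$ is finite-dimensional and $\mathcal A$-invariant. Splitting block by block gives

$$\varphi_0=\varphi^a+\varphi^b,\qquad\varphi^a\in X,\quad\varphi^b\in E_\mu,\quad\|\varphi^b\|\le C\|p(\mathcal A)\varphi_0\|.$$

Thus $\|\varphi^b\|$ is small. By (H) and the finite-dimensional Hautus test,

$$\|\varphi^a\|\le C\sum_{i<\dim X}\|\mathcal C\mathcal A^i\varphi^a\|.$$

Each term $\mathcal C\mathcal A^i\varphi^a=\partial_s^{2i}\mathcal CW(0)-\mathcal C\mathcal A^i\varphi^b$ is small, by Lemma 10 and (3). Hence $\|\varphi_0\|$ is small. ∎

### Proof of Theorem 4

Choose coordinates with $\Gamma\subset\{x_d=0\}$. For real $s$, write $W(is)=(U_1,U_2)$, and let $\Delta_{s,x}=\partial_s^2+\Delta$. Then

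$$\Delta_{s,x}U_1=-U_2,\qquad\Delta_{s,x}U_2=0,\qquad U_1=U_2=0\ \text{ on }\mathbb R\times\partial\Omega.$$

Odd reflection across an open face preserves these equations. So $U_1$ and $U_2$ satisfy analytic bounds with $M=e^{C\mu}$ near compact subsets of $\mathbb R\times(\Omega\cup\text{open faces})$. Below, smallness is understood on such compact sets.

Consider

$$P=2\partial_dU_1+x_dU_2.$$

It is harmonic, since $\Delta_{s,x}P=-2\partial_dU_2+2\partial_dU_2=0$.

On $\Gamma$, $P=2\partial_dU_1$ is small by Lemma 10, and $\partial_dP=2\partial_d^2U_1+U_2=0$ by oddness. By (PS), $P$ and $\nabla P$ are small up to every open face.

Since $\int_{\partial\Omega}x_d\nu_d=|\Omega|\ne0$, some face contains a nonempty open piece $\Gamma_1$ on which $|x_d\nu_d|\ge c>0$. There, write $\partial_d=\nu_d\partial_\nu+\partial_\tau$ with $\tau$ a constant tangent vector. On $\Gamma_1$ we have $U_1=U_2=\partial_\nu^2U_1=0$, so

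$$P=2\nu_d\,\partial_\nu U_1,\qquad\partial_\nu P=\nu_d^{-1}\partial_\tau P+x_d\,\partial_\nu U_2.$$

Thus $\partial_\nu U_2$ is small on $\Gamma_1$. By (PS), $U_2(0,\cdot)=\varphi_{0,2}$ is small on an interior ball. By (4), $\|\varphi_{0,2}\|$ is small.

Finally, subtract from $W$ the solution with datum $(0,\varphi_{0,2})$, whose observation is now small. The harmonic function $\cosh(s\sqrt{-\Delta})\varphi_{0,1}$ therefore has small Cauchy data on $\Gamma$. By (PS) and (4) again, $\|\varphi_{0,1}\|$ is small. ∎
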